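\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{\bf\large INFERENCE ON A DISTRIBUTION OF FIXED EFFECTS\\ IN AN ARBITRARY NETWORK}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fixed effects estimated from matched data, such as firm wage premia or teacher value-added, carry errors that are correlated through a network. We determine how accurately the distribution of the effects can be recovered on any given connected network, when each regression error has its own unknown distribution and the effects may be sorted arbitrarily across the network. The minimax risk is the sum of a sampling term, a bottleneck term, and an average power of effective resistances. The first two are exact up to constants, and the third up to logarithmic factors. No condition is placed on degrees, leverages, or the spectral gap. The bound is attained by correcting the empirical distribution with products of residual sums along edge-disjoint random paths. Knowing the errors to be normal would improve it by logarithmic factors at most. We also obtain normal limits and confidence intervals for the distribution function and its quantiles.
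\end{abstract}

\section{Introduction}

Consider $n$ firms, teachers, or regions with effects $\theta_1,\ldots,\theta_n$, and suppose that we want to know the distribution $F$ of these effects. In matched data an effect is only seen relative to another one. A worker who changes employer, or a student who changes teacher, yields one comparison
$$
y_e=\theta_i-\theta_j+u_e ,
$$
and the comparisons form the edges of a network. Since \citet{AKM} it has become routine to estimate the effects by least squares and to describe $F$ through the estimates $\vartheta_1,\ldots,\vartheta_n$. Estimation noise makes their empirical distribution too dispersed.

\citet{JW21} analyze this problem for independent estimates that are each based on $m$ observations. They find the bias of order $m^{-1}$ in the empirical distribution and quantile functions and show how to remove it; \citet{OY} treat a smoothed version. In a network the estimation errors are correlated, and the number of observations per unit no longer determines their size. \citet{JW19} give sufficient conditions for estimating individual effects and moments in this setting, and find that a leading teacher value-added network is very weakly connected. \citet{KSS} estimate variances and other quadratic forms without bias under unrestricted heteroskedasticity. To pass from moments to distributions, \citet{BD} assume that effects and errors are normal. To our knowledge it has been open how well $F$ can be estimated on a given network without such assumptions, and how to do inference on it.

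We give an answer for every connected network. If $F$ is an equally weighted mixture of distribution functions with $s$ derivatives, its minimax risk is
$$
\frac1{\sqrt n}+\beta+\frac1n\sum_{i=1}^n (v_i\wedge1)^{s/2},
$$
up to constants and a power of $\log n$ in the last term. Here $v_i$ is the variance of $\vartheta_i$ under unit error variances, and $\beta$ is the largest average displacement of the effects that the data cannot detect. The last term is the bias that survives every correction. It shrinks as $F$ gets smoother. The middle term does not, so a network with bottlenecks rules out root-$n$ inference however smooth $F$ is and however large the degrees are.

Our estimator rests on the fact that the least-squares weights form an electrical current, and that a current is an average of paths. The energy of the current is the expected overlap of two such paths \citep{BPP,LP}. When $\vartheta_i$ is precise, independent paths therefore rarely share an edge. Conditioning them to be disjoint creates a substitute for repeated measurements in any network. \citet{KSS} also use edge-disjoint paths, to estimate the variance of their estimator. To control the dependence across units we need a variant of the localization theorem for electrical flows of \citet{SRS}, which we prove by adapting the entropy argument of \citet{GNS}. The lower bound combines moment-matching priors \citep{LNS} with a partition of the network in the spirit of the higher-order Cheeger inequalities of \citet{LRTV} and \citet{LOT}.

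In recent related work, \citet{HZ} and \citet{FSWW} estimate a common prior from correlated normal estimates and from a normal linear regression, respectively. \citet{HR} study ridge regression on a stochastic block model with homoskedastic errors. \citet{LK} obtain minimax rates for smooth binomial mixtures, where units are independent. None of these papers combines unknown error distributions with sorting on an arbitrary network.

\section{Minimax risk on a given network}

The network is a connected multigraph without loops on the vertices $1,\ldots,n$. Write $\delta_i$ for the $i$th unit vector. An edge $e$ that compares $i$ with $j$ has regressor $x_e:=\delta_i-\delta_j$, and stacking the edges gives
$$
y=X\theta+u .
$$
The Laplacian is $L:=X'X$, with Moore--Penrose inverse $L^+$. Given known weights $w_i\in[0,1)$ that sum to one, the target is
$$
F(t):=\sum_i w_iF_i(t),\qquad F_i(t):=P(\theta_i\le t).
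$$
Effects with zero weight are unrestricted nuisance parameters. This covers the two-way model: take workers and firms as vertices and wage observations as edges, change the sign of the worker effects, and give the workers zero weight.

Fix an integer $s\ge2$ and a constant $M\ge1$.

\begin{assumption}\label{a1}
The errors $u_e$ are independent, with $E(u_e)=0$ and $E(u_e^{2s})\le M$.
\end{assumption}

\begin{assumption}\label{a2}
The $\theta_i$ with $w_i>0$ are independent of each other and of $u$. Their means $a_i$ satisfy $\sum_iw_ia_i=0$, and their distribution functions are $s$ times continuously differentiable with
$$
|F_i^{(r)}(x)|\le M(1+|x-a_i|)^{-4},\qquad r=1,\ldots,s .
$$
\end{assumption}

\noindent
Everything is conditional on the network and on whatever determines the error distributions. Those distributions may differ across edges and may be skewed or discrete. The $F_i$ may be related to them, and to the position of $i$ in the network, in any way. The restriction on the $a_i$ is a normalization.

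With $\bar\theta:=w'\theta$ and $b_i:=XL^+(\delta_i-w)$, the least-squares estimates are
$$
\vartheta_i:=b_i'y=\theta_i-\bar\theta+\xi_i,\qquad \xi_i:=b_i'u .
$$
The plug-in estimator is $\hat F(t):=\sum_iw_i1\{\vartheta_i\le t\}$ and the residuals are $\hat u:=y-X\vartheta$.

Let $\|\cdot\|$ be the Euclidean norm and $\ell:=1+\log n$. The number $v_i:=\|b_i\|^2>0$ is the effective resistance between vertex $i$ and the weighted population. Define
$$
N:=\sum_iw_i(v_i\wedge1)^{s/2},\qquad
\beta:=\max_{\phi\in\mathcal B}\sum_iw_i(|\phi_i|\wedge1),
$$
where $\mathcal B:=\{\phi\in\mathbb R^n: w'\phi=0,\ \|X\phi\|\le1\}$. Adding $\phi\in\mathcal B$ to the effects moves the mean of $y$ by a vector of length at most one, which cannot be detected reliably. With equal weights, $\beta\le(n\lambda)^{-1/2}$ for $\lambda$ the smallest non-zero eigenvalue of $L$.

The minimax risk of the network is
$$
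\mathcal R:=\inf_{\tilde F}\,\sup\, E\Big(\sup_t|\tilde F(t)-F(t)|\Big).
$$
The infimum is over all estimators and the supremum is over all distributions that satisfy Assumptions \ref{a1} and \ref{a2}. Our main result is the following.

\begin{proposition}\label{p1}
Let $M$ exceed a constant that depends only on $s$. There are constants $c,C>0$, depending only on $s$ and $M$, such that for every connected network and every weight vector
$$
c\,\big(\|w\|+\beta+\ell^{-3s}N\big)\ \le\ \mathcal R\ \le\ C\,\big(\|w\|+\beta+\ell^{s}N\big).
$$
The lower bound remains true if the errors are known to be standard normal and the loss is the absolute error at the single point $t=1$.
\end{proposition}

\begin{proof}
See Appendix A.
\end{proof}

\noindent
The result is not asymptotic. It gives the exact order of $\mathcal R$ whenever $\ell^sN\le\|w\|+\beta$, and gives it up to logarithms in all other cases. The parametric rate $\|w\|$, which is $n^{-1/2}$ under equal weights, requires $\beta=O(\|w\|)$ and $N=O(\ell^{3s}\|w\|)$. It is attained if $\beta=O(\|w\|)$ and $N=O(\ell^{-s}\|w\|)$.

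\section{Estimation and inference}

\subsection{Bias correction along disjoint paths}

Choose a threshold $0<\epsilon\le1/(4s^2)$. We correct the contributions of the units in
$$
T:=\{i: w_i>0,\ v_i\le\epsilon\}.
$$
If $T$ is empty, no correction is made and $Q$ below is zero. Otherwise write $w(T):=\sum_{j\in T}w_j$ and $p_j:=w_j1\{j\in T\}/w(T)$. For $i\in T$, the vector
$$
\tilde b_i:=XL^+(\delta_i-p)=b_i-\sum_jp_jb_j
$$
is the electrical current when one unit enters at $i$ and $p_j$ units leave at each $j$. On an edge with $x_e=\delta_j-\delta_k$, a positive entry is a current from $j$ to $k$.

Draw a random path as follows. Start at $i$. At a vertex $j$ whose outgoing edges carry a total current $o_j$, stop with probability $p_j/(p_j+o_j)$. Otherwise leave by an outgoing edge, chosen with probability proportional to its current. Record the path as the vector $\gamma$ with entry $\mathrm{sgn}(\tilde b_{ie})$ on the edges traversed and zero elsewhere, and call its endpoint $J$. Take $s-1$ independent paths $\gamma_1,\ldots,\gamma_{s-1}$. Let $E_i^*$ be the expectation over these paths, conditional on no two of them sharing an edge, and set
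$$
\hat m_{ir}:=E_i^*\Big(\prod_{k=1}^r\gamma_k'\hat u\Big),\qquad r=1,\ldots,s-1 .
$$
The conditioning event has probability at least one half (Lemma \ref{l:paths}), so these numbers can be approximated by rejection sampling.

To see what they do, note that $\vartheta_i+\gamma'\hat u=\gamma'y+\vartheta_J$ is another unbiased estimate of $\theta_i-\bar\theta$. Disjoint paths give independent errors, apart from the $\vartheta_J$, whose errors average out. Hence $\hat m_{ir}$ can stand in for $(\theta_i-\bar\theta-\vartheta_i)^r$ in a Taylor expansion around $\vartheta_i$. A single path may be long and noisy, but the average over paths has the precision of least squares.

Let $\kappa$ be a smooth kernel, supported on $[-1,1]$, with $\int\kappa=1$ and $\int x^r\kappa(x)\,dx=0$ for $r=1,\ldots,s-1$. Taking absolute values entry by entry, define
$$
\bar b:=\sum_jp_j|b_j|,\qquad g_i:=|b_i|+\bar b,\qquad h_i:=\|g_i\|,\qquad Q:=w(T)\,\|\bar b\| .
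$$
Our estimator is
$$
\check F(t):=\hat F(t)+\sum_{i\in T}w_i\sum_{r=1}^{s-1}\frac{(-1)^r\,\hat m_{ir}}{r!\,h_i^r}\,\kappa^{(r-1)}\Big(\frac{t-\vartheta_i}{h_i}\Big).
$$
The bandwidths $h_i$ and the number $Q$ are computed from the network and the weights alone.

\begin{proposition}\label{p2}
Under Assumptions \ref{a1} and \ref{a2}, on every connected network,
$$
E\Big(\sup_t|\check F(t)-F(t)|\Big)\le C\Big(\|w\|+\beta+\sqrt\epsilon\,Q+N+\sum_{i\notin T}w_i\Big)
\quad\text{and}\quad Q\le C\ell\beta,
$$
where $C$ depends only on $s$, $M$, and $\kappa$.
\end{proposition}

\begin{proof}
See Appendix B.
\end{proof}

\noindent
For $s=2$ there is one path, $\hat m_{i1}=\tilde b_i'\hat u=0$, and $\check F=\hat F$. The plug-in estimator is thus minimax up to logarithms when the densities are only assumed to have one derivative.

\subsection{Distribution function and quantiles}

Now take a sequence of networks, weights, distributions, and evaluation points $t$, with $s$ and $M$ fixed. Let $f_i$ and $f$ be the densities of $F_i$ and $F$, and put
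$$
V:=\sum_iw_i^2\,\mathrm{var}\big(1\{\theta_i\le t\}+f(t)\theta_i\big)+\sum_ed_e^2\,E(u_e^2),
\qquad d:=\sum_iw_if_i(t)\,b_i .
$$
The first part of $V$ would be present even without errors in $y$. The second comes from sorting. It is zero if $f_i(t)$ is the same for all $i$, and it can dominate in a weakly connected network. Let $\bar v:=\max\{v_i:w_i>0\}$, and use the threshold $\epsilon=\bar v$.

\begin{assumption}\label{a3}
(i) $s\ge3$, $|a_i|\le M$, and $E(u_e^2)\ge1/M$. (ii) $\bar v\to0$, $\max_iw_i/\|w\|\to0$, and $\liminf V/\|w\|^2>0$. (iii) $\sqrt{\bar v}\,Q+N=o(\sqrt V)$.
\end{assumption}

\noindent
The quantile $q(\tau):=\inf\{x:F(x)\ge\tau\}$ is estimated by $\check q(\tau):=\inf\{x:\check F(x)\ge\tau\}$.

\begin{proposition}\label{p3}
Under Assumptions \ref{a1}--\ref{a3},
$$
V^{-1/2}\big(\check F(t)-F(t)\big)\overset{d}{\to}\mathcal N(0,1).
$$
If $t=q(\tau)$ for a fixed $\tau\in(0,1)$ and $\liminf f(t)>0$, then also
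$$
V^{-1/2}f(t)\big(\check q(\tau)-q(\tau)\big)\overset{d}{\to}\mathcal N(0,1).
$$
\end{proposition}

\begin{proof}
See Appendix C.
\end{proof}

\noindent
For standard errors, pick a bandwidth $h$ and write $\kappa_h(x):=\kappa(x/h)/h$. Let $\hat f_i:=\kappa_h(t-\vartheta_i)$, $\hat f:=\sum_iw_i\hat f_i$, $\hat d:=\sum_iw_i\hat f_ib_i$, and
$$
\hat V:=\sum_iw_i^2\big(1\{\vartheta_i\le t\}-\check F(t)+\hat f\,\vartheta_i\big)^2+\sum_e\hat d_e^2\,\hat u_e^2 .
$$

\begin{proposition}\label{p4}
Let Assumptions \ref{a1}--\ref{a3} hold, and let $h\to0$ with $\sqrt{\bar v}+\|w\|=o(h)$ and $hQ=o(\sqrt V)$. Suppose that $\max_ex_e'L^+x_e\to0$ or that $\beta=o(\|w\|)$. Then
$$
\hat V=V+\sum_iw_i^2\big(F_i(t)-F(t)+f(t)a_i\big)^2+o_p(V).
$$
\end{proposition}

\begin{proof}
See Appendix C.
\end{proof}

\noindent
Since $Q\le\sqrt{\bar v}$, Assumption \ref{a3} ensures that admissible bandwidths exist. The leverage condition is automatic when all vertices have positive weight, because then $x_e'L^+x_e\le4\bar v$.

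With $z$ a normal critical value, the interval $\check F(t)\pm z\hat V^{1/2}$ has at least nominal asymptotic coverage, and its length is of order $V^{1/2}$. Coverage is exact if the $F_i$ coincide or if $V/\|w\|^2\to\infty$. The set of $t$ whose interval contains $\tau$ is a confidence set for $q(\tau)$, provided that the conditions hold at $t=q(\tau)$.

\section{Illustrations}

In the following analytic examples the $n$ units of interest have equal weights.

\paragraph{Panel data.}
Join each unit by $m$ edges to a hub of weight zero. Then $v_i=(1-1/n)/m$ and $\beta\le Q\le2(nm)^{-1/2}$. The risk is $n^{-1/2}+m^{-s/2}$ up to logarithms, and Assumption \ref{a3}(iii) holds if $n/m^s\to0$. Here $-\hat m_{i2}$ is essentially the within-unit sample variance divided by $m$. The term with $r=2$ in $\check F$ is then the analytic correction of \citet{JW21} with estimated variances, and the further terms remove bias of higher order.

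\paragraph{Local labor markets.}
Split the firms into $K\ge2$ markets of equal size, each tied to a common hub by $m$ edges. Let mobility within markets be so abundant that its noise is negligible. Then $v_i\asymp1/m$ and $\beta\asymp(Km)^{-1/2}$, so the risk is
$$
n^{-1/2}+(Km)^{-1/2}+m^{-s/2}
$$
up to logarithms. The degrees of the firms can be arbitrarily large and play no role. The plug-in bias is of order $m^{-1}$, so correcting it improves the rate only if $K$ and $n$ are large relative to $m$ and $m^2$, respectively.

\paragraph{Spatial mobility.}
Place the firms on a periodic grid of dimension $k\ge2$, with $m$ movers between neighbors. The slowest eigenvector of $L$ is a cosine, which gives $\beta\asymp m^{-1/2}n^{1/k-1/2}$. For $k=3$, root-$n$ estimation needs $m$ to be at least of order $n^{2/3}$, whatever $s$ is. For $k=2$ we have $v_i\asymp\ell/m$. If $\ell^6\le m\le n$, the minimax risk is then of exact order $m^{-1/2}$ for every $s$, and the plug-in estimator attains it. Neither more firms nor bias correction improves the rate.

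\section{Conclusions}

Three quantities that depend only on the network and the weights govern how well a distribution of fixed effects can be learned. One estimator attains the resulting bound on every network without knowledge of the error distributions, and it supports inference on the distribution function and its quantiles. We have not determined the exact power of the logarithm in the bias term. Covariates, errors that are dependent across edges, and the numerical performance of the estimator are also left open.

\appendix

\bigskip\noindent
\textbf{Notation for the appendices.} Constants $c$ and $C$ depend only on $s$, $M$, and $\kappa$. Absolute values, roots, logarithms, and inequalities apply to vectors entry by entry. For a vector $\mu$ and a set $A$, $\mu(A):=\sum_{i\in A}\mu_i$. For a random variable, $\|Y\|_2:=E(Y^2)^{1/2}$. A dot denotes a derivative. For all $\phi,z\in\mathbb R^n$,
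\begin{equation}
\phi_i-w'\phi=b_i'X\phi,\qquad \Big\|\sum_iz_ib_i\Big\|=\max_{\phi\in\mathcal B}z'\phi . \tag{$*$}
\end{equation}
In particular, $v_i=\max_{\phi\in\mathcal B}\phi_i^2$.

\section{Proof of Proposition \ref{p1}}

Let $D$ be the smallest odd integer with $D\ge3\ell$. Then $(2/3)^D\le1/n$ and $2^{-D}\le1/(2n)$. The following lemma finds groups of vertices that can be shifted separately, and almost undetectably, by amounts comparable to their standard errors.

\begin{lemma}\label{l:pack}
Either $N\le500\,\ell\beta$, or there are vectors $\phi^j\in[0,1]^n$ whose supports are non-empty, disjoint, and of total weight at most $1/2$, such that
$$
\sum_jw(A_j)\,\tau_j^s\ge c\,\ell^{-2s}N,\qquad
A_j:=\{i:\phi_i^j=1\},\quad\tau_j:=1\wedge\|X\phi^j\|^{-1}.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: an embedding.} Put $\nu_i:=w_i(v_i\wedge1)^{s/2}$ and $\mu_i:=\nu_i/v_i$. Choose a basis $\varphi^1,\ldots,\varphi^{n-1}$ of $\{\phi:w'\phi=0\}$ such that the $X\varphi^k$ are orthonormal and
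$$
\sum_i\mu_i\varphi_i^k\varphi_i^l=\rho_k1\{k=l\},\qquad\rho_1\ge\rho_2\ge\cdots\ge0 .
$$
By $(*)$, $\sum_k(\varphi_i^k)^2=v_i$, so $\sum_k\rho_k=N$. Hence $k\rho_k\ge N/\ell$ for some $k$. For $\phi\in\mathcal B$ we have $|\phi_i|\le\sqrt{v_i}$, and so
$$
\mu_i\phi_i^2\le w_i(v_i\wedge1)^{1/2}\,|\phi_i|/\sqrt{v_i}\le w_i(|\phi_i|\wedge1).
$$
Thus $\rho_1\le\beta$, and the first alternative holds if $k<500$.

Suppose that $k\ge500$, and let $\Phi_i:=(\varphi_i^l/\sqrt{\rho_l})_{l\le k}\in\mathbb R^k$. Then $\sum_i\mu_i\Phi_i\Phi_i'=I_k$, and the sum of $\|\Phi_i-\Phi_j\|^2$ over all edges $(i,j)$ is at most $k/\rho_k$.

\emph{Step 2: a random partition.} Draw independent standard normal vectors $Z_1,\ldots,Z_D$ in $\mathbb R^k$. For $\sigma\in\{-1,1\}^D$ define
$$
\psi_i^\sigma:=\min\big\{\|\Phi_i\|/D,\ (\sigma_1Z_1'\Phi_i)_+,\ldots,(\sigma_DZ_D'\Phi_i)_+\big\}.
$$
The $\psi^\sigma$ have disjoint supports. With $m_\sigma:=\sum_i\mu_i(\psi_i^\sigma)^2$ and $\mathcal E_\sigma:=\|X\psi^\sigma\|^2$ we claim that
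$$
E\sum_\sigma m_\sigma\ge\frac{k}{5D^2},\qquad
E\sum_\sigma\mathcal E_\sigma\le\frac{4Dk}{\rho_k},\qquad
E\sum_\sigma m_\sigma^2\le\frac{5k}{D^4}.
$$

The first bound holds because $\min_l|Z_l'\Phi_i|\ge\|\Phi_i\|/D$ with probability at least $1-\sqrt{2/\pi}>1/5$.

For the second, at most two of the $\psi^\sigma$ vary across a given edge $(i,j)$. Each squared increment is at most $\|\Phi_i-\Phi_j\|^2+\sum_l(Z_l'(\Phi_i-\Phi_j))^2$, which has mean $(D+1)\|\Phi_i-\Phi_j\|^2$.

For the third, the left side is at most $D^{-4}\sum_{i,j}\mu_i\mu_j\|\Phi_i\|^2\|\Phi_j\|^2\pi_{ij}$, where $\pi_{ij}$ is the probability that $i$ and $j$ lie in the same support. Pairs at an angle below $\pi/3$ contribute at most $4\sum_{i,j}\mu_i\mu_j(\Phi_i'\Phi_j)^2=4k$ to the sum. All other pairs have $\pi_{ij}\le(2/3)^D$ and contribute at most $k^2/n\le k$.

At most one support has weight above $1/2$. Discard it, together with all $\sigma$ for which $m_\sigma=0$. This lowers $E\sum m_\sigma$ by at most $\sqrt{5k}/D^2\le k/(10D^2)$. The remaining $\psi^\sigma$ are not constant, so they have $\mathcal E_\sigma>0$. Summing over them, H\"older's inequality gives
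$$
\Big(E\sum m_\sigma\Big)^3\le\Big(E\sum\frac{m_\sigma}{\mathcal E_\sigma}\Big)\Big(E\sum\mathcal E_\sigma\Big)\Big(E\sum m_\sigma^2\Big).
$$
Some realization therefore has $\sum m_\sigma/\mathcal E_\sigma\ge ck\rho_k/D^3\ge cN/\ell^4$. Fix it.

\emph{Step 3: truncation.} We use the dyadic truncation of \citet{Mazya}. For a remaining $\psi=\psi^\sigma$ and $l\in\mathbb Z$, let $\psi^{[l]}:=2^l\wedge(\psi-2^l)_+$. These are non-decreasing functions of $\psi$ that sum to $\psi$, so $\sum_l\|X\psi^{[l]}\|^2\le\mathcal E_\sigma$. Also, $\sum_l4^l\mu(\{\psi\ge2^{l+1}\})\ge m_\sigma/16$. Hence, for some $l$, the vector $\phi:=2^{-l}\psi^{[l]}\in[0,1]^n$ satisfies
$$
\mu(\{\phi=1\})/\|X\phi\|^2\ge m_\sigma/(16\mathcal E_\sigma).
$$

Group the resulting vectors by starting from singletons and merging two groups whenever their supports have joint weight at most $1/2$. At most three groups remain. The best of them is a family $(\phi^j)$ with the required supports and with
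$$
\sum_j\mu(A_j)/\|X\phi^j\|^2\ge cN/\ell^4 .
$$

\emph{Step 4: conclusion.} For $i\in A_j$ put $z_i:=1/(4v_i\|X\phi^j\|^2)$, and put $z_i:=0$ for all other $i$. On $A_j$ we have $\phi_i^j-w'\phi^j\ge1/2$, so $(*)$ gives $z_i\le1$. Thus $\tau_j^2=1\wedge4v_iz_i\ge z_i(v_i\wedge1)$. Step 3 says that $\sum_i\nu_iz_i\ge cN/\ell^4$. By Jensen's inequality,
$$
\sum_jw(A_j)\tau_j^s\ge\sum_i\nu_iz_i^{s/2}\ge N\Big(\frac1N\sum_i\nu_iz_i\Big)^{s/2}\ge c\,\ell^{-2s}N. \qedhere
$$
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p1}]
For the upper bound, apply Proposition \ref{p2} with $\epsilon=(2s\ell)^{-2}$. Then $\sqrt\epsilon\,Q\le C\beta$ and $\sum_{i\notin T}w_i\le\epsilon^{-s/2}N\le C\ell^sN$.

For the lower bound, let the errors be standard normal. We use Le Cam's argument in the following form. Suppose that two priors give laws of $y$ at total variation distance at most $1/2$. Suppose also that $E|F(1)-t_\pm|\le\eta$ under the respective priors, for numbers $t_+$ and $t_-$. Then every estimator of $F(1)$ has maximal risk at least $|t_+-t_-|/4-\eta$.

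Let $H$ be a smooth, symmetric, compactly supported distribution function whose density equals $1/8$ on $[-3,3]$. Below, $c_0\le1$ is a small positive constant that depends only on $s$. All distributions that we construct satisfy Assumptions \ref{a1} and \ref{a2} once $M$ is large enough.

\emph{The sampling term.} Let $\zeta$ be smooth and supported in $[-3,3]$, with $\int\zeta=0$ and $\zeta(1)=1$. Take $F_i=H\pm c_0(w_i/\|w\|)\zeta$. These have mean zero. The Kullback--Leibler divergence between the two laws of $\theta$ is at most a constant times $c_0^2$, and the two values of $F(1)$ differ by $2c_0\|w\|$. Hence the risk is at least $c\|w\|$.

\emph{The bottleneck term.} Let $\phi\in\mathcal B$ attain $\beta$. Changing its sign if necessary, we have $\sum_{\phi_i>0}w_i(\phi_i\wedge1)\ge\beta/2$. Let $\theta_i^0$ have distribution $H$ if $\phi_i>0$, and a fixed smooth symmetric distribution on $[-1,1]$ otherwise. Compare $\theta=\theta^0$ with $\theta=\theta^0+\phi$. Given $\theta^0$, the two laws of $y$ are normal with means at distance $\|X\phi\|\le1$, so their total variation distance is at most $1/2$. The shift leaves $F_i(1)=1$ unchanged if $\phi_i\le0$, and lowers $F_i(1)$ by at least $(\phi_i\wedge1)/8$ otherwise. Hence the risk is at least $\beta/64$.

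\emph{The bias term.} If $N\le500\,\ell\beta$ we are done. Otherwise take the vectors of Lemma \ref{l:pack}. We first show that
\begin{equation}\label{e:mean}
\sum_j\tau_j^2(w'\phi^j)^2\le8\beta^2 .
\end{equation}
For a unit vector $z\ge0$ let $\phi:=2^{-1/2}\sum_jz_j\tau_j\phi^j$. An edge meets at most two supports, so $\|X\phi\|\le1$. Further, $0\le\phi\le1$, and $\phi$ vanishes on a set of weight at least $1/2$. Using the centered version of $\phi$ in the definition of $\beta$ gives $\beta\ge w'\phi/2$. Maximizing over $z$ yields \eqref{e:mean}.

Put $r_j:=\tau_j/(\pi D)$. Let $\chi$ be smooth, even, supported in $[-2,2]$, and equal to one on $[-1,1]$. For $i\in A_j$ define
$$
H_i(x):=H(x)+c_0\,r_j^s\,\chi(x-1)\sin\big((x-1)/r_j\big),
$$
and let $H_i:=H$ for all other $i$. The first $s$ derivatives of the perturbation are bounded by a multiple of $c_0$, and it integrates to zero. So each $H_i$ is a distribution function with mean zero.

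Let the $B_j$ be independent $\mathrm{Binomial}(D,1/2)$ variables, all conditioned to be even under one prior and all conditioned to be odd under the other. Set
$$
\alpha_j:=\tau_j\Big(\frac{B_j}D-\frac12\Big),\qquad\psi:=\sum_j\alpha_j\phi^j,\qquad\theta_i:=\theta_i^0+\psi_i-w'\psi,
$$
where the $\theta_i^0\sim H_i$ are independent. Under both priors $E(\alpha_j)=0$ and $|\alpha_j|\le\tau_j/2$. Thus $E|w'\psi|\le\sqrt2\,\beta$ by \eqref{e:mean}, and $a_i=\psi_i-w'\psi$ lies in $[-1,1]$. Because $H$ is linear on $[0,2]$ and $\sum_iw_ia_i=0$,
$$
F(1)=H(1)-c_0\sum_jw(A_j)\,r_j^s\sin\big((\alpha_j-w'\psi)/r_j\big).
$$
As $D$ is odd, $\sin(\alpha_j/r_j)=\sin(\pi(B_j-D/2))$ equals $1$ for all $j$ under one prior and $-1$ for all $j$ under the other. So $F(1)$ is within $|w'\psi|$ of $H(1)\pm\Delta$, where
$$
\Delta:=c_0\sum_jw(A_j)\,r_j^s\ge c\,\ell^{-3s}N .
$$

It remains to bound the total variation distance. Switch the parities one at a time. Given $\theta^0$ and the other $\alpha$'s, a sufficient statistic for $\alpha_j$ is normal with mean $\|X\phi^j\|\alpha_j$ and variance one. Its densities under the two parities differ by $2^{1-D}$ times a $D$th finite difference of the standard normal density, with step $\|X\phi^j\|\tau_j/D\le1/D$. The $D$th derivative of that density has $L^1$ norm at most $\sqrt{D!}$. One switch therefore costs at most $2^{-D}D^{-D}\sqrt{D!}\le2^{-D}$ in total variation. There are at most $n$ switches, so the total is at most $1/2$.

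The risk is consequently at least $\Delta/2-\sqrt2\,\beta$. Together with the two earlier bounds this proves the claim.
\end{proof}

\section{Proof of Proposition \ref{p2}}

In the first three lemmas, the set $T$ is assumed to be non-empty whenever it appears.

\begin{lemma}\label{l:paths}
Let $i\in T$. A path satisfies $X'\gamma=\delta_i-\delta_J$, $J\sim p$, $E(\gamma)=\tilde b_i$, and $E|\gamma|=|\tilde b_i|\le g_i$. Given any one of the $s-1$ paths, the probability that all are pairwise edge-disjoint is at least $1-2s^2\epsilon\ge1/2$.
\end{lemma}

\begin{proof}
The potential $L^+(\delta_i-p)$ strictly decreases along the path, so no vertex is visited twice. Since $X'\tilde b_i=\delta_i-p$, the current into $j$ plus $1\{j=i\}$ equals $p_j+o_j$. By induction in order of decreasing potential, $j$ is visited with probability $p_j+o_j$. The path therefore stops at $j$ with probability $p_j$ and traverses $e$ with probability $|\tilde b_{ie}|$. This gives the first claims.

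Given a path $\gamma$, an independent path shares an edge with it with probability at most
$$
\sum_e|\gamma_e|\,|\tilde b_{ie}|=\gamma'\tilde b_i=(\delta_i-\delta_J)'L^+(\delta_i-p)=(b_i-b_J)'\tilde b_i\le4\epsilon .
$$
The last step uses $\|b_j\|\le\sqrt\epsilon$ on $T$. A union bound over the pairs completes the proof.
\end{proof}

\begin{lemma}\label{l:mom}
Let $Y=\sum B(e_1,\ldots,e_q)\,u_{e_1}\cdots u_{e_q}$ with $q\le s$, and let $\tilde Y$ be defined in the same way from $\tilde B$.

(i) If $|B|\le z_1\otimes\cdots\otimes z_q$ for non-negative vectors $z_k$, then $\|Y\|_2\le C\prod_k\|z_k\|$.

(ii) If $|B|\le z^{\otimes q}$, $|\tilde B|\le\tilde z^{\otimes q}$, and both arrays vanish whenever two indices coincide, then $|E(Y\tilde Y)|\le C(z'\tilde z)^q$.
\end{lemma}

\begin{proof}
The mean of a product of $2q$ errors is at most $M$ in absolute value, and it is zero unless each index occurs at least twice. For (i), group the terms of $E(Y^2)$ by the partition of the $2q$ positions into blocks of equal indices. A block $S$ has $|S|\ge2$ and contributes at most $\sum_e\prod_{k\in S}z_{ke}\le\prod_{k\in S}\|z_k\|$. For (ii), only the terms in which one index tuple is a permutation of the other survive.
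\end{proof}

\begin{lemma}\label{l:loc}
There is a probability vector $\omega$, supported on $T$, such that
\begin{equation}\label{e:groth}
\Big\|\sum_{i\in T}w_iz_ib_i\Big\|^2\le2\beta^2\sum_{i\in T}\omega_iz_i^2\qquad\text{for all }z .
\end{equation}
Moreover, $Q\le\beta\,(1+16\log(4n))$.
\end{lemma}

\begin{proof}
We use the little Grothendieck inequality in its dual semidefinite form \citep{Nesterov}. For a positive semidefinite matrix $A$ there is a diagonal matrix $\Lambda\succeq A$ with $\mathrm{tr}\,\Lambda\le\frac\pi2\max z'Az$, the maximum being over vectors of signs. Take $A_{ij}=w_iw_jb_i'b_j$ for $i,j\in T$. For $\phi\in\mathcal B$ we have $|\phi_i|\le1$ on $T$, so by $(*)$ this maximum is at most $\beta^2$. This proves \eqref{e:groth}.

Since $b_j=\tilde b_j+\sum_ip_ib_i$ and $\|\sum_{i\in T}w_ib_i\|\le\beta$, we have $Q\le\beta+\|\sum_{j\in T}w_j|\tilde b_j|\,\|$. Fix a unit vector $z\ge0$ indexed by the edges, and define
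$$
\mu_i:=\tfrac12\sum_{e\ni i}z_e^2+\omega_i+w_i+\tfrac1n .
$$
These numbers sum to $4$. Let $\Omega:=\mathrm{diag}(\mu)$ and $S_t:=\exp(-t\Omega^{-1}L)\,\Omega^{-1}$. For $t>0$ this matrix is symmetric with positive entries, $S_t\mu$ is the vector of ones, and $S_{2t}=S_t\Omega S_t$. As a bilinear form on vectors whose entries sum to zero, $\int_0^\infty S_t\,dt$ agrees with $L^+$. With $\eta=\eta^{k,t}:=S_t\delta_k$ we thus have $\mu'\eta=1$ and
\begin{equation}\label{e:heat}
\tilde b_{je}=2\int_0^\infty\sum_k\mu_k\,(x_e'\eta^{k,t})\,\big(\eta_j^{k,t}-p'\eta^{k,t}\big)\,dt .
\end{equation}

We bound both factors by $\|X\sqrt\eta\|$. On an edge $(i,j)$, $|x_e'\eta|=|x_e'\sqrt\eta|\,(\sqrt{\eta_i}+\sqrt{\eta_j})$. The Cauchy--Schwarz inequality and the definition of $\mu$ give
$$
\sum_ez_e|x_e'\eta|\le2\|X\sqrt\eta\|\,(\mu'\eta)^{1/2}=2\|X\sqrt\eta\| .
$$
Next let $a:=w'\sqrt\eta$, so that $a^2\le w'\eta$. Apply $(*)$ to $\sqrt\eta$, and apply \eqref{e:groth} with the coefficients $\mathrm{sgn}(\sqrt{\eta_j}-a)(\sqrt{\eta_j}+a)$. This gives
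$$
\sum_{j\in T}w_j|\eta_j-a^2|\le\sqrt2\,\beta\,\|X\sqrt\eta\|\,\big(2\omega'\eta+2w'\eta\big)^{1/2}\le2\beta\|X\sqrt\eta\| .
$$
By the triangle inequality, $\sum_{j\in T}w_j|\eta_j-p'\eta|\le4\beta\|X\sqrt\eta\|$.

Finally,
$$
-\frac{d}{dt}\sum_i\mu_i\eta_i\log\eta_i=(X\eta)'X\log\eta\ge4\|X\sqrt\eta\|^2 .
$$
The sum equals $\log(1/\mu_k)\le\log n$ at $t=0$ and tends to $\log(1/4)$. Hence $\int_0^\infty\|X\sqrt{\eta^{k,t}}\|^2dt\le\frac14\log(4n)$. Inserting the three bounds into \eqref{e:heat} gives $\sum_ez_e\sum_{j\in T}w_j|\tilde b_{je}|\le16\beta\log(4n)$. Maximize over $z$.
\end{proof}

\begin{lemma}\label{l:max}
Let $\Gamma_i$ be non-random signed measures with total mass one, total variation $K_i$, and support in $[-r_i,r_i]$. Define
$$
\mathbb G(x):=\sum_iw_i\int\big(1\{\theta_i+z\le x\}-F_i(x-z)\big)\,\Gamma_i(dz)
$$
and $\mathbb G_0(t):=\sum_iw_i(1\{\theta_i\le t\}-F_i(t))$. Then
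$$
E\sup_x|\mathbb G(x)|\le C\Big(\sum_iw_i^2K_i^2\Big)^{1/2},\qquad
E\sup_{|x-t|\le\delta}|\mathbb G(x)-\mathbb G_0(t)|\le C\Big(\sum_iw_i^2K_i^2(\delta+r_i)\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Each $\Gamma_i$ is an average of point masses of size $\pm K_i$ at locations $z_i\in[-r_i,r_i]$. By Jensen's inequality it suffices to fix these signs and locations. Symmetrize with independent random signs and condition on $\theta$. As $x$ grows, the symmetrized process runs through the partial sums of independent centered terms, ordered by $\theta_i+z_i$. Doob's inequality gives the first bound.

Because $\Gamma_i$ has mass one, the second bound follows from the same argument applied to $1\{\theta_i+z_i\le x\}-1\{\theta_i\le t\}$. Only units with $|\theta_i-t|\le\delta+r_i$ contribute, and this event has probability at most $2M(\delta+r_i)$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p2}]
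The bound on $Q$ is in Lemma \ref{l:loc}. For $i\in T$ we have $h_i\le\sqrt{v_i}+\|\bar b\|\le2\sqrt\epsilon\le1$. Also, $\|\sum_{i\in T}w_ig_i\|=2Q$.

\emph{Step 1: moments.} Let $i\in T$. From $X'\gamma=\delta_i-\delta_J$ we get
\begin{equation}\label{e:path}
\gamma'\hat u=\gamma'u+\xi_J-\xi_i=(\gamma+b_J-b_i)'u .
\end{equation}
So $\hat m_{ir}$ is a polynomial in $u$ and does not depend on $\theta$. By Lemma \ref{l:paths}, the expectation $E_i^*$ of a non-negative variable is at most twice its expectation under independent paths. Moreover, $E|\gamma+b_J-b_i|\le2g_i$. The coefficient array of $\hat m_{ir}$ is therefore bounded by $2(2g_i)^{\otimes r}$. With $\hat m_{i0}:=1$, Lemma \ref{l:mom} yields
\begin{equation}\label{e:m}
\|\hat m_{ir}\,\xi_i^l\|_2\le Ch_i^{r+l},\qquad r+l\le s .
\end{equation}

\emph{Step 2: sampling noise.} Let $\Gamma_i$ be the unit mass at $\xi_i$, to which we add, if $i\in T$, the signed density
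$$
\sum_{r=1}^{s-1}\frac{(-1)^r\hat m_{ir}}{r!\,h_i^{r+1}}\,\kappa^{(r)}\Big(\frac{z-\xi_i}{h_i}\Big).
$$
Then $\Gamma_i$ has mass one and depends only on $u$. By \eqref{e:m}, its total variation satisfies $E(K_i^2)\le C$. With $\bar F_i(x):=\int F_i(x-z)\,\Gamma_i(dz)$,
$$
\check F(t)=\mathbb G(t+\bar\theta)+\sum_iw_i\bar F_i(t+\bar\theta).
$$
Lemma \ref{l:max}, applied conditionally on $u$, gives $E\sup|\mathbb G|\le C\|w\|$.

\emph{Step 3: expansion.} For $i\notin T$ we only use $|\bar F_i-F_i|\le1$. For $i\in T$, integration by parts gives
$$
\bar F_i(x)=F_i(x-\xi_i)+\sum_{r=1}^{s-1}\frac{(-1)^r\hat m_{ir}}{r!}\,(F_i^{(r)}*\kappa_{h_i})(x-\xi_i).
$$
The moment conditions on $\kappa$ imply $|F_i^{(r)}*\kappa_{h_i}-F_i^{(r)}|\le Ch_i^{s-r}$. Expand $F_i^{(r)}(x-\xi_i)$ around $x$, with a remainder of order $|\xi_i|^{s-r}$, and collect terms. The result is
$$
\bar F_i(x)=F_i(x)+\sum_{q=1}^{s-1}\frac{(-1)^q}{q!}F_i^{(q)}(x)\,U_{iq}+R_i(x),\qquad
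U_{iq}:=\sum_{r=0}^q\binom qr\hat m_{ir}\,\xi_i^{q-r}.
$$
By \eqref{e:m}, $E\sup|R_i|\le Ch_i^s$, and $\sum_{i\in T}w_ih_i^s\le C(N+\sqrt\epsilon\,Q)$. The paths are exchangeable under $E_i^*$, so \eqref{e:path} gives
$$
U_{iq}=E_i^*\prod_{k=1}^q(\gamma_k'\hat u+\xi_i)=E_i^*\prod_{k=1}^q(\gamma_k'u+b_{J_k}'u).
$$

\emph{Step 4: the terms with $q\ge2$.} Multiply out the last product. A term with at least one factor $b_{J_k}'u$ has a coefficient array bounded by $2\,\bar b\otimes g_i^{\otimes(q-1)}$, up to the order of the factors. Its $L^2$ norm is at most $C\sqrt\epsilon\,\|\bar b\|$. After weighting and summing over $T$, these terms contribute at most $C\sqrt\epsilon\,Q$.

The remaining term is $W_{iq}:=E_i^*\prod_{k\le q}\gamma_k'u$. Its coefficients are bounded by $2g_i^{\otimes q}$. They vanish when two indices coincide, because the paths are disjoint. Lemma \ref{l:mom}(ii) gives $|E(W_{iq}W_{jq})|\le C(g_i'g_j)^q\le C\epsilon\,g_i'g_j$. Put $Y(x):=\sum_{i\in T}w_iF_i^{(q)}(x)W_{iq}$. By Assumption \ref{a2}, $F_i^{(q)}$ and $F_i^{(q+1)}$ have uniformly bounded $L^2(\mathbb R)$ norms. Therefore
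\begin{equation}\label{e:sob}
E\sup_xY(x)^2\le E\int(Y^2+\dot Y^2)\le C\epsilon\sum_{i,j\in T}w_iw_j\,g_i'g_j\le C\epsilon\,Q^2 .
\end{equation}

\emph{Step 5: the term with $q=1$.} Here $U_{i1}=\xi_i+\hat m_{i1}$. Without conditioning, $E(\gamma)'\hat u=\tilde b_i'\hat u=0$. By Lemma \ref{l:paths}, conditioning multiplies the law of $\gamma_1$ by a density that is within $C\epsilon$ of one. With \eqref{e:path}, the coefficient vector of $\hat m_{i1}$ is thus bounded by $C\epsilon g_i$. Arguing as in \eqref{e:sob}, the $\hat m_{i1}$ contribute at most $C\epsilon Q$.

What is left is $Z(x):=\sum_{i\in T}w_if_i(x)\xi_i$. By \eqref{e:groth},
$$
E\sup_xZ(x)^2\le E\int(Z^2+\dot Z^2)\le C\beta^2\sum_i\omega_i\int(f_i^2+\dot f_i^2)\le C\beta^2 .
$$

\emph{Step 6: conclusion.} We have shown that
\begin{equation}\label{e:exp}
\check F(t)=(F+\mathbb G-Z+R)(t+\bar\theta),\qquad
E\sup|R|\le C\Big(\sqrt\epsilon\,Q+N+\sum_{i\notin T}w_i\Big).
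\end{equation}
Finally, $|F(t+\bar\theta)-F(t)|\le M|\bar\theta|$ and $E(\bar\theta^2)\le C\|w\|^2$.
\end{proof}

\section{Proofs of Propositions \ref{p3} and \ref{p4}}

\begin{proof}[\bf Proof of Proposition \ref{p3}]
The set $T$ now contains all vertices of positive weight, so $Z(t)=d'u$ and $\|d\|\le M\beta$. Note that $\|w\|\le\max_iw_i/\|w\|\to0$, that $\beta\le\sqrt{\bar v}\to0$, and that $V\le C(\|w\|^2+\beta^2)\to0$.

Consider the terms in \eqref{e:exp}. By Assumption \ref{a3}(iii), $\sup|R|=o_p(\sqrt V)$. By \eqref{e:m}, $E(K_i^2|\xi_i|)\le\|K_i\|_2\|K_i\xi_i\|_2\le Ch_i$. Lemma \ref{l:max} with $r_i=h_i+|\xi_i|$ then gives
$$
E\sup_{|x-t|\le\delta}|\mathbb G(x)-\mathbb G_0(t)|\le C\|w\|\big(\delta+\sqrt{\bar v}\big)^{1/2}.
$$
As $s\ge3$, the argument of Step 5 also applies to $\dot Z$, so $\sup|\dot Z|=O_p(\beta)=o_p(1)$. Lastly, $f$ is Lipschitz and $\bar\theta=O_p(\sqrt V)$. For any random $\hat t=t+o_p(1)$ it follows that
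\begin{equation}\label{e:lin}
\check F(\hat t)-F(t)=f(t)(\hat t-t)+\Lambda+o_p\big(\sqrt V+|\hat t-t|\big),\qquad
\Lambda:=\mathbb G_0(t)+f(t)\bar\theta-d'u .
\end{equation}

The variable $\Lambda$ is a sum of independent centered terms, and its variance is $V$. The terms involving $\theta_i$ satisfy Lyapunov's condition, because $E|\theta_i|^{5/2}\le C$ and $\max_iw_i=o(\|w\|)$. For the others, write $d=X\psi$, where $L\psi$ vanishes at the vertices of weight zero. By the maximum principle, $\psi$ attains its extremes on $T$. Hence, by $(*)$,
$$
\max_e|d_e|\le\max_{i,j\in T}(b_i-b_j)'d\le2\sqrt{\bar v}\,\|d\| .
$$
Together with $\|d\|^2\le MV$ this gives $\sum_ed_e^4\le C\bar vV^2=o(V^2)$. So $\Lambda/\sqrt V$ is asymptotically standard normal, and $\hat t=t$ yields the first claim.

For the second claim, Proposition \ref{p2} and the lower bound on $f(t)$ imply $\check q(\tau)=t+o_p(1)$. Since $\check F$ is right-continuous, $\check F(\check q(\tau)-V)<\tau\le\check F(\check q(\tau))$. Applying \eqref{e:lin} at both points gives $f(t)(\check q(\tau)-t)=-\Lambda+o_p(\sqrt V)$.
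\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p4}]
Let $k_i(x):=\kappa_h(x-\theta_i-\xi_i)$ and $\bar k_i(x):=E(k_i(x)\mid u)$. Then $\hat f_i=k_i(t+\bar\theta)$ and
\begin{equation}\label{e:kb}
|\bar k_i(t+\bar\theta)-f_i(t)|\le C(h+|\xi_i|+|\bar\theta|).
\end{equation}
Let the vectors $z_i$ depend only on $u$, and put $Y:=\sum_iz_i(k_i-\bar k_i)$. The inequality $\sup\|Y\|^2\le\int(\|Y\|^2/h+h\|\dot Y\|^2)$ and the independence of the $\theta_i$ give
\begin{equation}\label{e:kv}
E\Big(\sup_x\|Y(x)\|^2\Bigm|u\Big)\le Ch^{-2}\sum_i\|z_i\|^2 .
\end{equation}
Taking $z_i=w_i$ and using \eqref{e:kb} shows that $\hat f=f(t)+o_p(1)$.

Write $\circ$ for the entrywise product. By Lemma \ref{l:mom}, $\|\hat u_e\|_2\le C$ and $\|\hat u_e\xi_i\|_2\le C\sqrt{\bar v}$. Also, $\|\hat u_e\bar\theta\|_2\le C\|w\|$ by independence. Use \eqref{e:kv} with $z_i=w_i\,b_i\circ\hat u$, and use \eqref{e:kb} with Minkowski's inequality. This gives
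$$
E\|(\hat d-d)\circ\hat u\|^2\le C\bar v\|w\|^2/h^2+Ch^2Q^2=o(V).
$$
Next, $E(\hat u_e-u_e)^2\le Cx_e'L^+x_e\le C$ and $\|d\|^2\le C(V\wedge\beta^2)$. Under either condition of the proposition we thus have $E\|d\circ(\hat u-u)\|^2=o(V)$. Finally, $\|d\circ u\|^2$ has variance at most $C\sum_ed_e^4=o(V^2)$. The second sum in $\hat V$ therefore equals $\sum_ed_e^2E(u_e^2)+o_p(V)$.

For the first sum, $\|\vartheta_i-\theta_i\|_2\to0$ uniformly over $T$, and the densities $f_i$ are bounded. So $E|1\{\vartheta_i\le t\}-1\{\theta_i\le t\}|\to0$ uniformly. As $\hat f$ and $\check F(t)$ are consistent, the sum equals
$$
\sum_iw_i^2\big(1\{\theta_i\le t\}-F(t)+f(t)\theta_i\big)^2+o_p(\|w\|^2).
$$
The squares are independent and uniformly integrable, and $\max_iw_i^2=o(\|w\|^2)$. The weak law of large numbers lets us replace each of them by its mean, which is
$$
\mathrm{var}\big(1\{\theta_i\le t\}+f(t)\theta_i\big)+\big(F_i(t)-F(t)+f(t)a_i\big)^2. \qedhere
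$$
\end{proof}

\end{document}
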